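\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\dd}{{\rm d}}
\newcommand{\e}[1]{\,{\rm e}^{#1}\,}
\newcommand{\ii}{{\rm i}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\caE}{{\mathcal E}}
\newcommand{\caH}{{\mathcal H}}
\newcommand{\caL}{{\mathcal L}}
\newcommand{\caT}{{\mathcal T}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\eps}{{\varepsilon}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title{Area law for the ground state of the quantum XY model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the gapless ground state of the spin 1/2 quantum XY model obeys the entanglement area law, without logarithmic correction, for rectangular regions in every dimension $d\geq2$. We also show that the free energy differs from the ground state energy by $O(T^{d+1-\eps})$, where $d+1$ is the exponent of Debye's law. The proofs rest on Ginibre's duplicated system.
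\end{abstract}

\maketitle

\section{Introduction \& results}
\label{sec intro}

The area law asserts that the entanglement entropy of a region, in the ground state of a local hamiltonian, is at most proportional to the size of its boundary \cite{ECP}. It is known for harmonic lattices \cite{PEDC}, for gapped chains \cite{Has}, and for gapped planar systems (see \cite{AAG} for a frustration-free setting and the preprint \cite{OAI} for the general case). It is also expected, when $d\geq2$, for gapless ground states that break a continuous symmetry. Spin-wave theory \cite{MG} and simulations \cite{KHIM} support this, but we know of no proof for the XY or Heisenberg models. There are general bounds of a thermodynamic nature \cite{BC,GA}. For instance, Brand\~ao and Cramer bound the entropy of a cube of side $\ell$ by $\ell^{d-1+1/(\gamma+1)}$, assuming that the specific heat is $O(T^\gamma)$.

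Following Ginibre \cite{Gin}, Benassi, Lees and Ueltschi \cite{BLU} considered two copies of the quantum XY model and found that all weights are nonnegative in the Bell basis. They deduced the signs of truncated correlations. We put the duplicated system to another use. Two copies also describe the model on a double cover of space-time, so that finite-size corrections become probabilities. We estimate these probabilities, and the area law follows.

Let $d\geq2$ and let $\Lambda=\prod_{i=1}^d\bbZ/L_i\bbZ$ be a torus whose sides $L_i\geq2$ are powers of 2. On $\caH_\Lambda=\otimes_{x\in\Lambda}\bbC^2$, with spin operators $S^\alpha=\frac12\sigma^\alpha$, the hamiltonian and the partition function are
\begin{equation}
H_\Lambda=-\sum_{x\in\Lambda}\sum_{i=1}^d\bigl(S^1_xS^1_{x+e_i}+S^2_xS^2_{x+e_i}\bigr),\qquad Z(\Lambda,\beta)=\Tr\e{-\beta H_\Lambda}.
\end{equation}
This is also the model of hard-core bosons at half filling. Its ground state $\langle\cdot\rangle$, the limit $\beta\to\infty$ of the Gibbs state, is pure \cite{Mat} and has long-range order \cite{KLS}. For $A\subset\Lambda$, let $\Ent(A)$ be the von Neumann entropy of its restriction to $A$, and let $|\partial A|$ be the number of edges that leave $A$. Throughout, $c$ and $C$ denote positive constants that depend on $d$ only.

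Our main result is the area law.

\begin{theorem}
\label{thm area}
Assume that all sides of $\Lambda$ are equal. Then for every rectangular box $A\subsetneq\Lambda$, we have
\[
\Ent(A)\leq C|\partial A|.
\]
For an arbitrary nonempty set with $|A|\leq\frac12|\Lambda|$, we have $\Ent(A)\leq C|\partial A|\log(2|A|)$.
\end{theorem}

The bounds are uniform in $\Lambda$, so they hold in every infinite volume limit of these states. Theorem \ref{thm area} is deduced in Section \ref{sec entropy} from the following estimate on finite-size corrections.

\begin{theorem}
\label{thm finite size}
There is a number $e_0$ and, for every $\eps>0$, a constant $C_\eps$ such that for all $\Lambda$ and all $\beta\geq2$, with $r=\min(\beta,L_1,\dots,L_d)$, we have
\[
0\leq\frac{\log Z(\Lambda,\beta)}{\beta|\Lambda|}+e_0\leq C_\eps\,r^{-d-1+\eps}.
\]
\end{theorem}

The power $d+1$ is the one predicted for a Goldstone mode with linear dispersion \cite{HL}. The number $e_0$ is the ground state energy per site. Let $f(T)$ and $s(T)$ be the free energy and the entropy per site in infinite volume, at temperature $T$.

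\begin{corollary}
\label{cor Debye}
For every $\eps>0$ we have, as $T\to0$,
\[
e_0-f(T)=O(T^{d+1-\eps}),\qquad s(T)=O(T^{d-\eps}).
\]
\end{corollary}

The first bound is Theorem \ref{thm finite size} in the limit of large $\Lambda$. The second follows from $Ts(T)\leq f(T)-f(2T)$, which holds by concavity. We do not prove matching lower bounds, and we do not remove the logarithm for regions of arbitrary shape. The method uses the absence of an $S^3S^3$ coupling, so it does not cover the Heisenberg model.

The proof of Theorem \ref{thm finite size} occupies Sections \ref{sec double}--\ref{sec walk}. The two copies disagree along strands, and we need the probability that no closed strand winds an odd number of times around the torus. Rewiring the strands at random bounds it below by a ratio of determinants of a simple random walk (Section \ref{sec double}). The Bell basis shows that the graph of this walk fills space-time (Section \ref{sec typical}). The walk is then diffusive, and it has few winding loops (Section \ref{sec walk}).

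\section{Entanglement from finite-size corrections}
\label{sec entropy}

In this section we use a basis where $S^1$ and $S^2$ are real symmetric matrices.

\subsection{The transfer operator}

We recall reflection positivity \cite{DLS,FILS} in a convenient form. Fix $\beta$ and a direction, say the first. A letter is a pair $(y,\alpha)$, where $y$ is a site of the cross-section and $\alpha\in\{1,2\}$. A word $w$ is a finite sequence of letters with increasing times in $[0,\beta]$. Counting letters and integrating over times defines a finite measure $\dd w$.

Consider a slab of $a$ layers with hamiltonian $H_a$. Let $K_a(w,w')$ be the time-ordered product obtained from $\e{-\beta H_a}$ by inserting the operators $S^\alpha_y$ of $w$ in the first layer, and those of $w'$ in the last layer. If $L_1=a+a'$, the expansion in the bonds between two slabs reads
\begin{equation}
\label{Dyson}
\e{-\beta H_\Lambda}=\iint K_a(w,w')\otimes K_{a'}(w',w)\,\dd w\,\dd w'.
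\end{equation}
For a real operator $O$ on the slab, let $\caT_O$ be the operator on $L^2(\dd w)$ with bounded kernel $\Tr OK_a(w,w')$. Its adjoint corresponds to the mirror image of $O$. The same expansion with $n$ slabs gives
\[
\Tr(O_1\otimes\dots\otimes O_n)\e{-\beta H_\Lambda}=\Tr\caT_{O_1}\cdots\caT_{O_n}.
\]
In particular $Z(\Lambda,\beta)=\Tr\caT^{L_1}$, where the self-adjoint operator $\caT$ corresponds to one layer and $O=1$. Hence
\begin{equation}
\label{monotone}
\frac{\log Z(\Lambda,\beta)}{\beta|\Lambda|}\quad\text{decreases when a side is doubled, or when $\beta$ increases.}
\end{equation}

Let $\Lambda$ have equal sides $L\geq2\ell$, where $\ell$ is a power of 2, and let $\Lambda'=(\bbZ/2\ell\bbZ)^d$. For a real projector $O$ on the cube $\{1,\dots,\ell\}^d$, let $O^\Lambda$ be the product of its $|\Lambda|/\ell^d$ images under successive reflections. Then
\begin{equation}
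\label{chess}
\langle O\rangle^{|\Lambda|/\ell^d}\leq\langle O^\Lambda\rangle,\qquad
\Tr O^\Lambda\e{-\beta H_\Lambda}\leq\bigl(\Tr O^{\Lambda'}\e{-\beta H_{\Lambda'}}\bigr)^{|\Lambda|/|\Lambda'|}.
\end{equation}
The first inequality is the chessboard estimate, that is, H\"older's inequality for transfer operators in each direction. The second follows in each direction from $\Tr(\caT_O\caT_O^*)^n\leq(\Tr\caT_O\caT_O^*)^n$.

\subsection{Half of a torus}

We assume Theorem \ref{thm finite size} for the rest of the section, and we subtract $e_0|\Lambda|$ from $H_\Lambda$. Then
\begin{equation}
\label{input}
0\leq\log Z(\Lambda,\beta)\leq C\beta|\Lambda|\,r^{-5/2}.
\end{equation}
In particular, the ground state energy is at most 0. Let $\ell\geq2$, and view $\Phi=\e{-\ell H_{\Lambda'}}$ as a vector of $\caH_{\Lambda'}\otimes\caH_{\Lambda'}$. The next lemma estimates a partition function on a surface with conical points, as in the replica method \cite{CC}.

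\begin{lemma}
\label{lem half}
Separate the sites with $1\leq x_i\leq\ell$, in both factors, from the other sites. The sum of the Schmidt coefficients of $\Phi$ for this cut is at most $\e{C\ell^{d-1}}$.
\end{lemma}

\begin{proof}
Take $i=1$. Let $G(a,b)$ be the same sum for $\e{-bH}$ on the torus with first side $2a$ and other sides $2\ell$, cut in two halves. Identify the halves by reflection. By \eqref{Dyson}, $\e{-bH}=\iint K_a\otimes K_a$. This is a positive semidefinite matrix across the cut, so $G(a,b)$ is its trace:
\[
G(a,b)=\iint\Tr K_a(w,w')K_a(w,w')^{\sf T}\,\dd w\,\dd w'.
\]
We read this formula in two ways. First, $G(a,b)=(\Omega,\e{-bH}\Omega)$, where $\Omega=\sum_n\varphi_n\otimes\varphi_n$ and $(\varphi_n)$ is the real basis of one half. Therefore $G(a,2b)\leq\|\e{-bH}\|\,G(a,b)$.

Second, $K_a^{\sf T}$ is the same product in reverse order. Let $\hat w$ be the word $w$ followed by its time reversal, and let $\caT$ be the transfer operator at inverse temperature $2b$. For $a\geq2$,
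\[
G(a,b)=\iint\caT^a(\hat w,\hat w')\,\dd w\,\dd w'=(v,\caT^{a-2}v),\qquad v(w')=\int\caT(\hat w,w')\,\dd w.
\]
For even $a$ this gives $G(2a,b)\leq\|\caT\|^aG(a,b)\leq(\Tr\caT^{2a})^{1/2}G(a,b)$.

Both prefactors are bounded by \eqref{input}. For dyadic $2\leq r<\ell$ we get
\[
\log G(2r,2r)\leq\log G(r,r)+C\ell^{d-1}r^{-1/2}.
\]
The errors are summable, and $\log G(2,2)\leq C\ell^{d-1}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm area}}

Let $K=C\ell^{d-1}$ with $C$ large. Call a set of tensor factors of $\caH_{\Lambda'}\otimes\caH_{\Lambda'}$ $q$-compressible if, for every $\kappa\geq K$, it carries a real projector $\Pi$ of rank at most $\e{q\kappa}$ with $\|(1-\Pi)\Phi\|\leq\e{-\kappa}$. The $d$ sets of Lemma \ref{lem half} are 4-compressible: keep the Schmidt coefficients above $\e{-3\kappa}$. So is the first copy of $\caH_{\Lambda'}$, since $\Tr\Phi\leq\e{K}$ by \eqref{input}. We also have $\|\Phi\|^2\leq\e{K}$.

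The intersection of two $q$-compressible sets is $(8q+8)$-compressible. (This is an approximate form of a rank inequality of \cite{CHLW}.) Indeed, let $\Pi_1,\Pi_2$ be their projectors for the parameter $4\kappa$, and let $M_1,M_2$ be the partial traces of $\Pi_1,\Pi_2$ on the intersection. Let $O$ be the spectral projector of $M_1$ on $[0,\e{-(4q+8)\kappa}]$. The rank of $1-O$ is at most $\e{(8q+8)\kappa}$, and
\[
\|\Pi_1O\Pi_2\|^2\leq\Tr M_1OM_2O\leq\e{-8\kappa}.
\]
Hence $\|O\Phi\|^2\leq(\|\Phi\|^2+2\|\Phi\|)\e{-4\kappa}\leq\e{-2\kappa}$.

The cube $\{1,\dots,\ell\}^d$ of the first copy is the intersection of our $d+1$ sets. It therefore carries a real projector $O$ such that $1-O$ has rank at most $\e{CK}$ and $\Tr O\e{-2\ell H_{\Lambda'}}\leq\e{-2K}$. The ground state energy is at most 0, so $\langle O^\Lambda\rangle\leq\Tr O^\Lambda\e{-2\ell H_\Lambda}$. Using \eqref{chess} and $O^{\Lambda'}\leq O$, we find $\langle O\rangle\leq\e{-2K/2^d}\leq\ell^{-d}$. Measuring $O$ increases the entropy, so
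\[
\Ent(\{1,\dots,\ell\}^d)\leq\log2+CK+\langle O\rangle\,\ell^d\log2\leq C\ell^{d-1}.
\]
A box with sides at most $\ell$ is the intersection of two translates of this cube. By strong subadditivity, its entropy is also at most $C\ell^{d-1}$. A box $A\neq\Lambda$ with shortest side $a$ is a disjoint union of $C|A|/a^d$ or fewer boxes with sides at most $\min(a,L/2)$. Subadditivity gives $\Ent(A)\leq C|A|/a\leq C|\partial A|$.

For a general set $A$, let $A_j$ be the union of the dyadic cubes of side $2^j$ that are more than half filled by $A$. Then $A_0=A$, and $A_j$ is empty once $2^{jd}\geq2|A|$. Consider a cube of side $2^j$ in $A_j\triangle A_{j+1}$. Both $A$ and its complement fill a fraction at least $2^{-d-1}$ of its parent. By isoperimetry, the parent contains at least $c2^{j(d-1)}$ edges of $\partial A$. Adding or removing a cube changes the entropy by at most the entropy of that cube. Thus $|\Ent(A_j)-\Ent(A_{j+1})|\leq C|\partial A|$, and we sum over $j$. \qed

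\section{The duplicated system}
\label{sec double}

From now on, time is the direction 0, with period $L_0=\beta$, and $D=d+1$. All periods $L_0,\dots,L_d$ belong to $\{r,2r\}$, where $r$ is a power of 2. We fix $\eps>0$, small depending on $d$, and we take $r$ large depending on $\eps$. We set
\[
N=r^\eps,\qquad h=Nr^{-D},\qquad V=\beta|\Lambda|.
\]
Let $X=\sigma^1$, $Y=\sigma^2$, and $H^h=H_\Lambda-h\sum_xX_x$. Let $Z$ be the partition function of $H^h$. Fix a direction $i\in\{0,\dots,d\}$, and let $\hat Z$ be the partition function with the period $L_i$ doubled. We shall prove the following.

\begin{proposition}
\label{prop double}
We have $\hat Z\geq Z^2\exp(-N^C)$.
\end{proposition}

\subsection{Strands}

In the basis of $\sigma^3$, the trace is an integral over time-periodic configurations $\eta(x,t)\in\{0,1\}$ with two kinds of events. A particle may hop to an empty neighbour, with weight $\frac12$. A site may flip, with weight $h$. Let $\omega=(\eta,\eta')$ be two independent copies, with law $\bbP$. A point $(x,t)$ is \emph{odd} if $\eta\neq\eta'$ there, and \emph{even} otherwise.

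An event changes the parity of each site that it touches. Hence a hop joins two vertical odd intervals, and a flip terminates one. The odd set thus forms \emph{strands}, which are either closed loops or \emph{open} paths between two flips. We orient them upwards where $(\eta,\eta')=(1,0)$ and downwards where $(\eta,\eta')=(0,1)$. This is consistent at hops. Exchanging the copies along a strand reverses it and preserves the weight. Given $\eta+\eta'$, the orientations are therefore independent and uniform. This is the double-dimer picture; see \cite{BG} for the link between the XY model and dimers, and \cite{EL} for a classical analogue.

Call a loop \emph{twisted} if its winding number in direction $i$ is odd, and let $W$ be the number of twisted loops.

\begin{lemma}
\label{lem cover}
We have $\hat Z/Z^2=\bbP(W=0)$.
\end{lemma}

\begin{proof}
A configuration on the doubled torus is a pair $(\eta,\eta')$ whose members are exchanged across a hyperplane normal to direction $i$. Given $\eta+\eta'$, it amounts to an orientation of the strands that is reversed at each crossing of this hyperplane. A twisted loop has no such orientation, and every other strand has two.
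\end{proof}

\subsection{The Bell basis}

For an operator $a$, write $a_\pm=a\otimes1\pm1\otimes a$. We use the key lemma of \cite[Section 3]{BLU}, with the axes relabelled. \emph{There is an orthonormal basis of $\bbC^2\otimes\bbC^2$, made of joint eigenvectors of $X\otimes X$ and $Y\otimes Y$, in which $X_+$, $X_-$, $Y_+$ and $-Y_-$ have nonnegative matrix elements.}

Since $(ab)_+=\frac12(a_+b_++a_-b_-)$, the matrix $-H^h_+$ is nonnegative in the product basis. Expanding $\Tr\e{-\beta H^h_+}$ in this basis defines a probability measure $\bbQ$. Under $\bbQ$, the eigenvalues $\chi^1(x,t)$ and $\chi^2(x,t)$ of $X_x\otimes X_x$ and $Y_x\otimes Y_x$ are jointly defined random signs.

For a single copy, $-H^h$ has nonnegative off-diagonal elements in the basis of $X$, and also in the basis of $Y$. Let $\xi^1(x,t)$ and $\xi^2(x,t)$ be the corresponding $\pm1$ valued processes.

\begin{lemma}
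\label{lem Bell}
Under $\bbQ$, each $\chi^\alpha$ has the law of the product of two independent copies of $\xi^\alpha$. The process $\tau=\frac12(\chi^1+\chi^2)$ has the following law. Sample $\omega$, put $\tau=0$ at even points and $\tau=1$ on open strands, and give an independent uniform sign to each loop.
\end{lemma}

\begin{proof}
It is enough to compare moments, which are time-ordered correlation functions. The first claim is then clear. The operator $\frac12(X\otimes X+Y\otimes Y)$ vanishes on even states and exchanges $(1,0)$ with $(0,1)$. Inserting it at several points imposes that they be odd and that the orientation change there. This is possible exactly when each loop carries an even number of insertions, and the number of orientations is then unchanged. These are the moments of the process described above.
\end{proof}

\subsection{Marks}

Let $R$ be the smallest power of 2 above $(\log\log r)^3$, and let $\delta=2^{-\lceil\sqrt R\rceil}$. Notice that $\exp(R^C)\leq N$ for any $C$, once $r$ is large. Multiples of $\delta$ are called \emph{grid times}. Between consecutive grid times, we partition $\Lambda$ into cubes of side $2R$. The partition is shifted by $Rv$, where $v$ runs cyclically through $\{0,1\}^d$ as time advances. The resulting space-time boxes of height $\delta$ are the \emph{slots}. A slot is \emph{vacant} if no event touches it and if it has at least two even sites.

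\begin{lemma}
\label{lem surgery}
Let $x,y$ be two odd sites of a vacant slot. There is a sequence of at most $CR^{2d}$ hops inside the slot that restores the initial state and has the following effect. The two oriented strands through $x$ and $y$ exchange their exits from the slot, and the other strands keep theirs. Any new loop lies inside the slot.
\end{lemma}

\begin{proof}
View the pair $(\eta,\eta')$ at each site as a token. An even token can be exchanged with any neighbouring token by at most two hops. In this move an odd token carries its strand along, and two even tokens create at most a small loop.

The cube is 2-connected, and it remains so when a corner is removed. As in the fifteen puzzle, we can thus bring the token of $x$ to a corner and then the token of $y$ next to it. We complete them to a unit square with two even tokens. This takes at most $CR^{2d}$ moves.

If the two odd tokens are equal, we exchange them by turning around the square, and we put the even tokens back. If they differ, a particle of $\eta$ hops from one to the other and back. In both cases, we finish by undoing the preparatory moves in reverse order.
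\end{proof}

Fix one such sequence for each state and each pair $\{x,y\}$. If it has $m$ hops, the configurations of the slot that realise it have total weight $(\delta/2)^m/m!\geq1/N$. Given $\omega$, we mark the slots independently, with at most one mark each.
\begin{itemize}
\item A vacant slot receives the mark $\{x,y\}$ with probability $1/N$, for each pair of odd sites. This mark is \emph{off}.
\item A slot whose events are exactly the sequence of $\{x,y\}$ receives the mark $\{x,y\}$ with probability $m!\,(2/\delta)^m/N$. This mark is \emph{on}.
\end{itemize}
A marked slot has total weight $1/N$ in either state. Given the marks and the configuration outside the marked slots, the on/off states are therefore independent and uniform.

Erase the events inside marked slots, and cut the odd set at all remaining events and at all grid times. We call the resulting vertical intervals \emph{segments}. Each mark has two segments. Let $\pi(e)$ be the segment that follows $e$ along its strand, where the successors of the two segments of a mark are exchanged if the mark is on. The last segment of an open strand has no successor. Up to loops inside slots, the orbits of $\pi$ are the strands of $\omega$.

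Let $U$ be the union of the open strands and of the twisted loops, viewed also as a set of segments. A mark is \emph{free} if both its segments belong to $U$. View $\pi$ as a 0-1 matrix on $U$, and let $P$ be its average over independent uniform states of the free marks. This is the transition matrix of a random walk on $U$, killed at the ends of the open strands. Its row and column sums are at most 1.

For nearby segments, let $\Delta(e,e')$ be the displacement in direction $i$ from the midpoint of $e$ to that of $e'$. For $z\in\bbC$, put $P_z(e,e')=P(e,e')\e{z\Delta(e,e')}$, and define $\pi_z$ likewise. Let $z_0$ be the purely imaginary number of smallest modulus, in the upper half-plane, with $\e{z_0L_i}=-1$.

\begin{lemma}
\label{lem det}
Let $\mathcal F$ be generated by the marks, the configuration outside the marked slots, the set $U$, and the states of the marks that are not free. Then
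\[
\bbP(W=0\,|\,\mathcal F)\geq\frac{\det(1-P)}{\det(1-P_{z_0})}.
\]
\end{lemma}

\begin{proof}
Changing the states of free marks rearranges $U$ into open strands and loops. The set $U$ is unchanged exactly when all these loops are twisted. Let $\mathbf P$ and $\mathbf E$ refer to independent uniform states of the free marks. Then the left side equals
\[
\mathbf P(\pi\text{ has no cycle})\big/\mathbf P(\text{all cycles of }\pi\text{ are twisted}).
\]
We have
\[
\det(1-\pi_z)=\prod_{\text{cycles }\gamma}\bigl(1-\e{zL_i\,{\rm wind}(\gamma)}\bigr).
\]
For $z=0$, this is the indicator that there is no cycle. For $z=z_0$, it is at least 1 if all cycles are twisted, and it is 0 otherwise.

Switching a mark with segments $e_1,e_2$ and successors $e_1',e_2'$ changes $\pi_z$ by a matrix of rank one. This is because
\begin{equation}
\label{additive}
\Delta(e_1,e_1')+\Delta(e_2,e_2')=\Delta(e_1,e_2')+\Delta(e_2,e_1').
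\end{equation}
The determinant is thus affine in each of these perturbations, so that $\mathbf E\det(1-\pi_z)=\det(1-P_z)$.
\end{proof}

The last identity is akin to the BEST theorem on Eulerian circuits. Related averages appear in network models \cite{BCC} and in the expected characteristic polynomials of random swaps \cite{MSS}.

\section{Typical configurations}
\label{sec typical}

We now show that $U$ fills space-time and that its strands are linked by free marks. \emph{Blocks} are the dyadic space-time cubes of side $R$. Let $k=\lceil\log^2r\rceil$.

\subsection{Estimates for one copy}

The Trotter formula and H\"older's inequality for Schatten norms give, for any matrix function $M(t)$,
\begin{equation}
\label{Holder}
\Bigl|\Tr\mathsf T\!\exp\int_0^\beta\bigl(-H^h+M(t)\bigr)\dd t\Bigr|\leq Z\exp\int_0^\beta\|{\rm Re}\,M(t)\|\,\dd t.
\end{equation}
Here $\mathsf T$ denotes time ordering, and ${\rm Re}$ the hermitian part. H\"older's inequality also shows that the joint density of any finite family of distinct events is at most the product of their weights.

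Let $\xi$ be $\xi^1$ or $\xi^2$, and let $\bar\xi$ be its space-time average. We use the Gaussian domination of Dyson, Lieb and Simon \cite{DLS}:
\begin{equation}
\label{GD}
\bbE\exp\Bigl(\tfrac12\sum_{x}\sum_{j=1}^d\int g_j\,\nabla_j\xi\,\dd t\Bigr)\leq\exp\bigl(\tfrac12\|g\|_2^2\bigr).
\end{equation}
Its proof, by the Trotter formula and reflections, allows for the field $h$ and for real functions $g_j(x,t)$ that depend on time.

\begin{lemma}
\label{lem concentration}
Let $n\leq k$. Let $F$ be a union of $n$ sets $B_j\times\{t_j\}$ at mutual distances at least $kR/2$, where the $B_j$ are dyadic cubes of side $R$ in $\Lambda$. For every function $u$ with $|u|\leq1$ and every $\theta\in(0,1)$, we have
\[
\bbP\Bigl(\Bigl|\sum_Fu\,(\xi-\bar\xi)\Bigr|\geq\theta nR^d\Bigr)\leq2\e{-c\theta^2nR^{d-1}}.
\]
\end{lemma}

\begin{proof}
Let $g=(g_0,\dots,g_d)$ be a space-time vector field with $|g|\leq1$, where $g_0$ has bounded variation in time. We claim that
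\begin{equation}
\label{GD full}
\bbE\exp\sum_x\int\xi\,{\rm div}g\leq\e{C\|g\|_2^2}.
\end{equation}
By Cauchy--Schwarz, we can treat space and time separately. The spatial part is \eqref{GD}. A field $\partial_tg_0$ coupled to $\sigma^\alpha$ is removed by conjugating with $\exp\sum_xg_0(x,t)\sigma^\alpha_x$. The first order change of $H^h$ is antihermitian. Its hermitian part thus changes by at most $C\sum_xg_0(x,t)^2$ in norm, and \eqref{Holder} applies.

Let $\nu$ be the measure with masses $u$ on $F$, and write $\nu$ minus its mean as a divergence. A function of mean zero on a cube of side $\rho$ is the divergence of a field that is supported in the cube and bounded by $C\rho$ times its supremum. We first spread each of the $n$ parts of $\nu$ uniformly over its block. This takes a field bounded by $C$, of squared norm at most $CnR^{d+1}$.

We then spread the mass over successive dyadic parents, and finally over the torus. If a parent of side $\rho$ contains $m$ parts, the field there is at most $Cm(R/\rho)^d$. We have $m\leq1$ for $\rho<ckR$, and $m\leq k$ always. Since $d\geq2$, the sum $g$ of these fields satisfies $|g|\leq C$ and $\|g\|_2^2\leq CnR^{d+1}$. Apply \eqref{GD full} to $\pm c\theta g/R$ and use Markov's inequality.
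\end{proof}

\begin{lemma}
\label{lem order}
There is $\mu>0$, depending on $d$ only, such that
\[
\bbP(\bar\xi^1\leq\mu)\leq C\e{-\mu N},\qquad\bbP(|\bar\xi^2|\geq\theta)\leq2\e{-\theta^2N/2}\quad\text{for all }\theta>0.
\]
\end{lemma}

\begin{proof}
We first take $h=0$ and adapt the argument of Kennedy, Lieb and Shastry \cite{KLS} to our tori. Let $\hat g(p)$ and $b(p)$ be the Fourier transforms of the equal-time and Duhamel correlations of $S^1$. Let $a_j$ and $a'_j$ be the nearest-neighbour correlations of $S^1$ and $S^3$ in direction $j$, with averages $a$ and $a'$ over $j$. Positivity in the basis of $Y$ gives $|a'_j|\leq a_j$. Comparison with a product state gives $a\geq\frac18-o(1)$ as $r\to\infty$.

Put $\gamma(p)=\frac1d\sum_j\cos p_j$. The Falk--Bruch inequality (see \cite{DLS}) and \eqref{GD} give
\[
\hat g(p)\leq b(p)+\Bigl(\tfrac12\beta\,b(p)\sum_j(a_j-a_j'\cos p_j)\Bigr)^{1/2},\qquad b(p)\leq\frac1{2\beta d(1-\gamma(p))}.
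\]
We insert this in $a=|\Lambda|^{-1}\sum_p\hat g(p)\gamma(p)$, pass to the integral, and symmetrise over the directions using the concavity of the square root. As $\beta/|\Lambda|\to0$, we obtain
\[
a\leq\frac{b(0)}{|\Lambda|}+\tfrac12\sqrt a\,I_d+o(1),\qquad I_d=\int\max(\gamma,0)\sqrt{\frac{1+\gamma}{1-\gamma}}\,\frac{\dd p}{(2\pi)^d}.
\]
It is shown in \cite{KLS} that $I_d\leq I_2\approx0.65$, which is less than $2^{-1/2}$. Hence $\bbE(\bar\xi^1)^2=4b(0)/|\Lambda|\geq c$. By symmetry, $\bar\xi^1\geq2\mu$ with probability at least $c$, for some $\mu>0$. The field tilts this measure by $\e{hV\bar\xi^1}$, and $hV\geq N$. The first bound follows.

By rotation invariance, $\bbE\e{\lambda V\bar\xi^2}$ is the ratio of the partition functions with fields $\sqrt{h^2+\lambda^2}$ and $h$. It is at most $\e{V\lambda^2/2h}$, and we take $\lambda=\pm\theta h$.
\end{proof}

\subsection{Good blocks}

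For a block $B\times I$, let $B^+$ and $I^+$ be concentric and three times as large. The block is \emph{good} if the following conditions hold, and \emph{bad} otherwise.
\begin{itemize}
\item[(G1)] The events that touch $B^+\times I^+$ are at least $2^{d+2}\delta$ apart in time.
\item[(G2)] At each grid time of $I^+$, at least three sites of $B$ lie on open strands.
\item[(G3)] At each grid time of $I^+$, at least two sites of $B$ are even.
\end{itemize}
Two blocks are $*$-adjacent if their closures meet. For a dyadic space-time cube $Q$, let $J_U(Q)$ be the net displacement in direction $i$ of the strands of $U$ inside $Q$.

\begin{proposition}
\label{prop typical}
With probability tending to 1 as $r\to\infty$, the following hold.
\begin{itemize}
\item[(a)] Each block is touched by at most $N$ events. There are at most $N^2$ flips in total, at mutual distances at least $N^4$.
\item[(b)] Every $*$-connected set of bad blocks has diameter less than $k^2$, in units of blocks.
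\item[(c)] For every dyadic cube $Q$ of side $\rho\geq R$, we have $|J_U(Q)|\leq N\rho^d$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) We use the bound on the densities of events. A given block fails with probability at most $(CR^D)^{\lceil N\rceil}/\lceil N\rceil!$. The expected number of flips is at most $CN$. The expected number of pairs of flips within distance $N^4$ is at most $CN^{4D+2}r^{-D}$.

(b) We use a union bound over well separated blocks, in the spirit of \cite{Rat}. If (b) fails, there are $k$ bad blocks at mutual distances at least $k$, all within distance $k^2$ of the first one. Among them, $n\geq k/3$ violate the same condition. There are at most $\exp(Ck\log\log r)$ choices for these blocks. The probability that they all violate (G1) is at most $(CR^{2d+1}\delta)^n\leq\e{-ck\sqrt R}$, which is small enough.

For (G2) and (G3), we also choose the offending grid times, in at most $\e{Ck\sqrt R}$ ways. This gives a set $F$ as in Lemma \ref{lem concentration}. Suppose that $F$ has at most $2n$ points on open strands. The signs of the loops are symmetric, so $\sum_F\tau\leq2n$ with conditional probability at least $\frac12$. Suppose instead that $F$ has at most $n$ even points. Then $\sum_F(\chi^1-\chi^2)\leq2n$, since $\chi^1=\chi^2$ wherever $\tau\neq0$. By Lemma \ref{lem Bell}, each of these two events has probability at most
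\begin{equation}
\label{overlap}
2\,\bbQ\Bigl(\sum_F\chi^1-\Bigl|\sum_F\chi^2\Bigr|\leq4n\Bigr).
\end{equation}
Each $\chi^\alpha$ is distributed as a product $\xi\xi'$ of independent copies, and
\[
\sum_F\xi\xi'=\sum_F\xi'(\xi-\bar\xi)+\bar\xi\sum_F(\xi'-\bar\xi')+\bar\xi\,\bar\xi'\,nR^d.
\]
Apply Lemma \ref{lem concentration} with $u=\xi'$ and with $u=1$, and then Lemma \ref{lem order}, all with $\theta=\mu^2/10$. Outside an event of probability $C\e{-ckR}+C\e{-cN}$, we get
\[
\sum_F\chi^1\geq8\theta nR^d,\qquad\Bigl|\sum_F\chi^2\Bigr|\leq3\theta nR^d.
\]
So \eqref{overlap} is at most $C\e{-ckR}+C\e{-cN}$, which beats the number of choices.

(c) The net displacement $J(Q)$ of all strands is the difference of the integrated currents $j(Q)$ and $j'(Q)$ of the two copies. We claim that $\bbE\e{\pm j(Q)/\rho^d}\leq C$. If $i\geq1$, then $j(Q)$ is a net number of hops. For $|\lambda|\leq1$, the weight $\e{\lambda j(Q)}$ changes the hermitian part of each bond of $Q$ by $O(\lambda^2)$. By \eqref{Holder}, $\bbE\e{\lambda j(Q)}\leq\e{C\lambda^2\rho^D}$.

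If $i=0$, then $j(Q)=\frac12\int\sum_{x\in B}\sigma^3_x\,\dd t$, where $B$ is the base of $Q$. Fold the time circle at $0$ and $\beta/2$, and exchange 0 and 1 in the second half, which is a symmetry of $H^h$. We obtain two copies on $[0,\beta/2]$ for which all sites are odd at both ends. Their strands are oriented independently, and each meets time 0 at most twice. Conditionally on the strands, $\sum_{x\in B}\sigma^3_x$ is then a sum of at most $\rho^d$ independent symmetric terms bounded by 2. Hence $\bbE\exp(\lambda\sum_B\sigma^3_x)\leq\e{2\lambda^2\rho^d}$. The claim follows from Jensen's inequality in time, since $d\geq2$.

Finally, $J_U(Q)$ is the average of $J(Q)$ over the orientations of the loops outside $U$. So $\bbE\e{\pm J_U(Q)/\rho^d}\leq C$, and a union bound gives (c).
\end{proof}

\subsection{Connectivity}

\emph{Cells} are the dyadic cubes whose side lies in $[N,2N)$. A segment belongs to the cell that contains its midpoint. Two segments of $U$ are \emph{neighbours} if $P(e,e')+P(e',e)\geq\frac12$. The proof of the next lemma follows the sprinkling argument of Benjamini and Tassion \cite{BT}.

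\begin{lemma}
\label{lem connect}
Let $\omega$ satisfy (a) and (b). With conditional probability tending to 1, uniformly in $\omega$, any two segments of $U$ in the same cell or in adjacent cells are joined by a chain of neighbours that stays within distance $N^4$.
\end{lemma}

\begin{proof}
Fix a cell. Consider concentric cubes $Q_0\supset\dots\supset Q_k$ around it, made of blocks. The radius of $Q_k$ is about $10N$, and each shell $Q_j\setminus Q_{j+1}$ consists of $\lceil N^2\rceil$ subshells of thickness $10k^2$ blocks. The radius of $Q_0$ is then less than $N^3$. Call \emph{pieces} the portions into which $Q_0$ cuts the strands of $U$. By (a), there are at most $r^{D+1}$ pieces, and each of them reaches the boundary of $Q_0$. Two pieces are \emph{linked} if they pass through a common vacant slot.

Consider a good block $B\times I$. The events that touch $B^+$ divide $I^+$ into intervals. By (G1) and (G3), each interval that meets $I$ contains a vacant slot over every cube of the $2^d$ partitions that contains $B$. In such an interval, every piece in $B^+$ is thus linked to the open strands in $B$. By (G2), one of these open strands survives the next event. Hence all pieces that visit $B^+\times I$ are joined by chains of links inside $B^+\times I^+$. The same follows for the pieces that visit a nearest-neighbour path of good blocks.

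Next, two pieces that cross a subshell visit the two ends of a path of good blocks inside it. Indeed, by (b), each piece visits a block within distance $k^2+1$ of the middle surface that is neither bad nor enclosed by a $*$-cluster of bad blocks. Join these two blocks along the middle surface, and go around the bad clusters. This is possible because the exterior $*$-boundary of a finite $*$-connected subset of $\bbZ^D$ is nearest-neighbour connected \cite{DP,Tim}.

At stage $j$, we glue two pieces if they carry the two segments of an off mark lying in $Q_0\setminus Q_j$. Let $n_j$ be the number of resulting classes that meet $Q_j$. Suppose that at least two of these classes meet $Q_{j+1}$. By the above, each such class is linked to another class in every subshell of $Q_j\setminus Q_{j+1}$. Each of these $\lceil N^2\rceil$ slots receives the corresponding mark with probability $1/N$, independently of one another and of the earlier stages. So, except with probability $r^{D+1}\e{-N}$, every such class is glued to another class that meets $Q_j$.

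It follows that $n_{j+1}\leq\max(1,n_j/2)$ for all $j$, and $n_k=1$, outside an event of probability $kr^{D+1}\e{-N}$. The marks that we used are free. Consecutive segments are neighbours, and the two segments of a free mark have a common neighbour. A union bound over the cells completes the proof.
\end{proof}

\section{The random walk}
\label{sec walk}

Let $v(e)=\sum_{e'}P(e,e')\Delta(e,e')$ be the drift of the walk, so that $|v(e)|\leq CR$. We say that $(U,P)$ is \emph{regular} if the following conditions hold.
\begin{itemize}
\item[(R1)] Each cell contains between 1 and $N^C$ segments of $U$, and $U$ contains an open strand.
\item[(R2)] The conclusion of Lemma \ref{lem connect} holds.
\item[(R3)] For every dyadic cube $Q$ of side $\rho\geq N$, we have $|\sum_{e\in Q}v(e)|\leq N^C\rho^d$.
\end{itemize}
Regularity is $\mathcal F$-measurable, and its probability tends to 1. Indeed, (R1) follows from (a), (b) and (G2). For (R3), Eq.\ \eqref{additive} shows that $\sum_{e\in Q}v(e)$ equals $\sum_{e\in Q}\Delta(e,\pi(e))$, up to the contribution of the marks near the boundary of $Q$. The latter sum telescopes along strands. It equals $J_U(Q)$, up to $CR$ for each flip and for each segment or event near the boundary. We conclude with (a) and (c).

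\subsection{Winding loops of the walk}

\begin{lemma}
\label{lem walk}
If $(U,P)$ is regular, then $\det(1-P_{z_0})\leq\exp(N^C)\det(1-P)$.
\end{lemma}

\begin{proof}
Let $\caL_z=1-P_z$. For real functions $f$ on $U$, let $\caE(f)=(f,\caL_0f)$. Since $P$ is doubly substochastic,
\[
\caE(f)\geq\tfrac12\sum_{e,e'}P(e,e')\bigl(f(e)-f(e')\bigr)^2+\tfrac12\sum_{e\text{ without successor}}f(e)^2.
\]
Choose a segment in each cell, and let $\varphi$ be the restriction of $f$ to these segments, viewed as a function on the lattice of cells. Summing along the chains of (R2), and using (R1), we get
\begin{equation}
\label{Poincare}
\sum_e\bigl(f(e)-\varphi({\rm cell}(e))\bigr)^2+\|\nabla\varphi\|^2\leq N^C\caE(f).
\end{equation}
Every segment is connected to one without successor, so $\caE(f)\geq c|U|^{-2}\|f\|^2$. Notice that $|U|\leq r^{D+1}$. In particular, $P$ has spectral radius less than 1.

Let $m_n(t)\geq0$ be the contribution to $\Tr\e{-t\caL_0}$ of the closed walks with winding number $n$. Then $\Tr\e{-t\caL_z}=\sum_n\e{znL_i}m_n(t)$. Expanding the logarithms in powers of $P$ gives
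\begin{equation}
\label{loop measure}
\log\frac{\det\caL_{z_0}}{\det\caL_0}=2\int_0^\infty\sum_{n\text{ odd}}m_n(t)\,\frac{\dd t}t.
\end{equation}

\emph{Short times.} We use an exponential tilt, as in Davies' method \cite{Dav}. We first claim that
\begin{equation}
\label{drift}
\Bigl|\sum_ev(e)f(e)^2\Bigr|\leq N^C\Bigl(\caE(f)^{1/2}\|f\|+r^{-1}\|f\|^2\Bigr).
\end{equation}
By \eqref{Poincare}, we may replace $f(e)^2$ by $\psi({\rm cell}(e))$, where $\psi=\varphi^2$. Let $\psi_Q$ be the average of $\psi$ over a dyadic cube $Q$. We write $\psi$ as its average over the cube of side $r$, plus the differences $\psi_Q-\psi_{Q'}$ between successive cubes $Q$ and their parents $Q'$.

If $Q$ has side $\rho$, the $\ell^1$ Poincar\'e inequality gives $|\psi_Q-\psi_{Q'}|\leq N^C\rho^{-d}\sum_{Q'}|\nabla\psi|$. By (R3), each of the $O(\log r)$ scales thus contributes at most
\[
N^C\sum|\nabla\psi|\leq N^C\|\nabla\varphi\|\,\|\varphi\|.
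\]
The cubes of side $r$ contribute at most $N^Cr^{d-D}\|\varphi\|^2$. Since $\|\varphi\|\leq\|f\|$, this proves \eqref{drift}.

Now take $z=\pm N/r$ and expand $\e{z\Delta}$ to second order. We obtain
\[
-(f,\caL_zf)\leq-\caE(f)+z\sum_ev(e)f(e)^2+CR|z|\,\caE(f)^{1/2}\|f\|+CR^2z^2\|f\|^2.
\]
By \eqref{drift}, the right side is at most $\|f\|^2/t_0$, where $t_0=r^2N^{-C_1}$ and $C_1$ depends on $d$ only. Hence $\|\e{-t\caL_z}\|\leq{\rm e}$ for $t\leq t_0$, and
\[
\sum_{n\neq0}m_n(t)\leq C|U|\e{-N}.
\]
For $t\leq1$ and $n\neq0$, we also have $m_n(t)\leq{\rm e}\,t\,m_n(1)$. So the times $t\leq t_0$ contribute $o(1)$ to \eqref{loop measure}.

\emph{Long times.} Let $\lambda_j$ be the eigenvalues of the symmetric part of $\caL_0$. The Trotter formula and H\"older's inequality give
\[
\sum_nm_n(t)=\Tr\e{-t\caL_0}\leq\sum_j\e{-t\lambda_j}.
\]
Suppose that $\varphi$ has mean zero on each dyadic cube of side $\rho\geq N$. Then \eqref{Poincare} and the Poincar\'e inequality in these cubes give $\|f\|^2\leq N^C\rho^2\caE(f)$. These are at most $C(r/\rho)^D$ linear conditions on $f$. Choose $\rho$ of order $rN^{-C_2}$, with $C_2$ so large that $N^C\rho^2\leq t_0/N$.

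By the min-max principle, all but $N^C$ of the eigenvalues are at least $N/t_0$. Their contribution to the integral over $t\geq t_0$ is at most $2|U|\e{-N}$. Each remaining eigenvalue is at least $c|U|^{-2}$, and it contributes at most $C\log r$. Thus \eqref{loop measure} is at most $N^C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm finite size}}

Lemmas \ref{lem cover}, \ref{lem det} and \ref{lem walk} give
\[
\hat Z/Z^2\geq\bbP\bigl((U,P)\text{ is regular}\bigr)\exp(-N^C),
\]
which proves Proposition \ref{prop double}. Removing the field changes $\log Z$ and $\log\hat Z$ by at most $2hV\leq CN$. The proposition therefore also holds at $h=0$.

Let $\phi(r)$ be the value of $\log Z/(\beta|\Lambda|)$ when $h=0$ and all $D$ periods equal $r$. We double the periods one at a time. With \eqref{monotone}, this gives
\[
0\leq\phi(r)-\phi(2r)\leq r^{-D+C\eps}
\]
for all large $r$. Hence $\phi(r)$ decreases to a limit $-e_0$ along the powers of 2. Since $C$ does not depend on $\eps$, we can rename $\eps$ and obtain $\phi(r)+e_0\leq C_\eps r^{-D+\eps}$ for all $r\geq2$.

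For general $\Lambda$ and $\beta$, the monotonicity \eqref{monotone} places $\log Z/(\beta|\Lambda|)$ between $-e_0$ and $\phi(r')$, where $r'$ is the largest power of 2 that does not exceed $\min(\beta,L_1,\dots,L_d)$. \qed

{
\renewcommand{\refname}{\small References}
}

\end{document}
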